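# Central limit theorems for the real zeros of random polynomials with general coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove central limit theorems for the number of real zeros of random trigonometric, Jacobi, elliptic and Weyl polynomials with i.i.d. non-Gaussian coefficients. We also treat polynomials attached to radial weights, and general orthogonal polynomials in the bulk. The coefficients may be discrete and asymmetric. For trigonometric and orthogonal polynomials we assume a finite fourth moment, and in the trigonometric case we show that it is necessary for linear growth of the variance. For the elliptic, Weyl and radial ensembles, finite variance suffices and the variance asymptotics are universal. All these results follow from one theorem on random analytic functions.

## 1. Introduction

Throughout, $\xi$ is a real random variable with mean $0$ and variance $1$, and all coefficients are independent copies of $\xi$. Zeros are counted with multiplicity, and the zero function is given the count $0$. We say that $N_n$ *satisfies the CLT* if $(N_n-\mathbb EN_n)/\sqrt{\operatorname{Var}N_n}$ converges in law to a standard Gaussian.

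### Previous results

Bayraktar [B] found the asymptotic mean number of real zeros for ensembles attached to radial weights, assuming $\mathbb E|\xi|^{2+\delta}<\infty$. His proof uses the local universality method of Tao and Vu [TV], which is not precise enough to detect fluctuations.

For **Gaussian** coefficients, the variance and the CLT are known in the following cases.

- Trigonometric polynomials: Granville and Wigman [GW]; see also [ADL]. On a full period, $\operatorname{Var}N_n\sim c_Gn$ with $c_G\approx0.558$.
- Elliptic polynomials: Dalmao [D]. Here $\mathbb EN_n=\sqrt n$ and $\operatorname{Var}N_n\sim c_E\sqrt n$ with $c_E>0$.
- Weyl polynomials: Do and Vu [DV].
- Orthogonal polynomials on bulk intervals: Lubinsky and Pritsker [LP], and Do, H. Nguyen, O. Nguyen and Pritsker [DNNP].

For **non-Gaussian** coefficients, the CLT was long known only for Kac-type polynomials [M, NV, DNO]. Recently Aguirre and Nguyen [AN], building on [ANW], proved it for Weyl polynomials with subgaussian coefficients, assumed symmetric when all real zeros are counted. Their proof uses the fact that distant zeros depend on essentially disjoint sets of coefficients. Trigonometric and orthogonal polynomials have no such independence.

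For trigonometric polynomials, the variance was found by Bally, Caramellino and Poly [BCP] under a Doeblin condition, and by Do, H. Nguyen and O. Nguyen [DNN] assuming sufficiently many moments. Angst and Poly [AP1] proved CLTs for related smooth statistics. The CLT for the zero count in all the classical ensembles is Conjecture 1.2 of [AN]. Non-Gaussian coefficients and the edges of the support are also posed as problems in [DNNP].

### New results

**Theorem 1 (trigonometric polynomials).** Let $N_n$ count the zeros of $\sum_{k=1}^n(\xi_k\cos kx+\xi_k'\sin kx)$ in a fixed interval of length $2\pi\nu$, where $0<\nu\le1$. If $\mathbb E\xi^4<\infty$, then $N_n$ satisfies the CLT, and
$$\mathbb EN_n=\frac{2\nu n}{\sqrt3}+o(\sqrt n),\qquad \frac{\operatorname{Var}N_n}{n}\to \nu c_G+\frac{2\nu^2}{15}(\mathbb E\xi^4-3)>0 .$$
If $\mathbb E\xi^4=\infty$, then $\operatorname{Var}N_n/n\to\infty$.

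**Theorem 2 (orthogonal polynomials).** Let $p_k$ be the orthonormal polynomials of a compactly supported measure $\mu$ on $\mathbb R$. Let $P_n=\sum_{k=0}^n\xi_kp_k$, and assume $\mathbb E\xi^4<\infty$.

(a) Suppose $\mu$ is regular in the sense of Stahl and Totik. Suppose that on an interval $[a',b']$ it is absolutely continuous with positive continuous density, and that the $p_k$ are uniformly bounded there. Then the number of zeros of $P_n$ in any interval $[a,b]\subset(a',b')$ has variance $\asymp n$ and satisfies the CLT.

(b) Let $d\mu=(1-x)^\alpha(1+x)^\beta dx$ on $[-1,1]$, with $\alpha,\beta>-1$. Then the total number $N_n$ of real zeros satisfies the CLT, and
$$\frac{\operatorname{Var}N_n}n\to \frac{c_G}2+\frac{\mathbb E\xi^4-3}{15}>0.$$

The assumptions on $\mu$ in (a) are those of the Gaussian theorem in [DNNP].

Next, let $c_0,\dots,c_n>0$, possibly depending on $n$, and put $D_j=\log\big(c_j^2/(c_{j-1}c_{j+1})\big)$. Consider the following condition.

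**(R)** There are $p,q\in\{0,1\}$ and a continuous function $\omega>0$ on $[0,1]$ such that, with $d_j=n(j/n)^p(1-j/n)^q$, we have $d_jD_j\asymp1$ for $0<j<n$, and $d_jD_j-\omega(j/n)\to0$ as $\min(j,n-j)\to\infty$.

**Theorem 3 (elliptic, Weyl and radial ensembles).** Assume (R), with no further assumption on $\xi$. The total number $N_n$ of real zeros of $\sum_{j=0}^n\xi_jc_jx^j$ satisfies the CLT, and
$$\mathbb EN_n\sim\frac{\sqrt2}{\pi}\sum_{0<j<n}\sqrt{D_j}\asymp\sqrt n,\qquad \operatorname{Var}N_n\sim c_E\,\mathbb EN_n .$$
Condition (R) holds for $c_j=\binom nj^{1/2}$ and for $c_j=(j!)^{-1/2}$. It also holds for the ensembles $c_j^{-2}=\int_{\mathbb C}|z|^{2j}e^{-2nV}dA$ of [B], whenever $V\in C^2(\mathbb C)$ is radial, $\Delta V>0$, and $V(z)\ge(1+\epsilon)\log|z|$ for large $|z|$.

These theorems prove the conjecture of [AN] for the trigonometric, Jacobi, elliptic and Weyl ensembles, under weaker moment assumptions than conjectured. For general measures we treat only the bulk.

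### Method

The zero count of $f$ is essentially a winding number of the curve $(f,f')$, a classical fact behind the formulas of [AP2]. Averaging over the centre of winding turns it into a Fourier integral.

We need accuracy only $o(\sqrt T)$, where $T$ is the order of the number of zeros. Frequencies slightly above $\sqrt T$ therefore suffice. In this range, lattice resonances are removed simply by varying the point of evaluation (Lemma 6), with no Diophantine input. The count is then close in $L^2$ to a smooth statistic, to which we apply Chatterjee's second-order Poincaré inequality [C].

## 2. The general theorem

All objects depend on $n$, but the constants $C,c>0$ do not. We write $\langle a,b\rangle=\sum a_kb_k$, without conjugation, and $|\cdot|$ for the Euclidean norm of a vector or tensor.

Let $T\to\infty$. Let $J$ be a compact interval of length $\asymp T$, or a union of two such intervals at distance at least $T$. Put $J^+=\{z\in\mathbb C:\operatorname{dist}(z,J)<4\}$. Let $u=(u_k):J^+\to\mathbb C^m$ be holomorphic and real on the real axis. Assume:

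- **(H1)** $\int_{J^+}|\langle a,u(z)\rangle|^2dA(z)\le C|a|^2$ for all $a\in\mathbb R^m$.
- **(H2)** $|u_k|\le CT^{-1/2}$ on $J^+$, for all $k$.
- **(H3)** For each $d$ there is $c_d>0$ such that, for large $n$ and all $t\in J$, the Gram matrix of $u(t),u'(t),\dots,u^{(d)}(t)$ is at least $c_d\,\mathrm{Id}$.
- **(H4)** For $a\in\mathbb R^m$, on each component of $J$ the function $\langle a,u'\rangle$ vanishes identically or has at most $T^C$ zeros.

Write $\boldsymbol\xi=(\xi_k)$, and let $N$ count the zeros of $f=\langle u,\boldsymbol\xi\rangle$ in $J$. Let $N^G$ be this count for standard Gaussian coefficients $G_k$. Put
$$\lambda_k=\tfrac12\mathbb E[N^G(G_k^2-1)],\qquad v_k=(u_k,u_k',u_k'').$$
We consider two cases.

- **(A)** $\mathbb E\xi^4<\infty$. Here we put $\kappa=\mathbb E\xi^4-3$.
- **(B)** $\iint_{J^2}\sum_k|v_k(t)||v_k(s)|\,dt\,ds\le CT$. Here we put $\kappa=0$.

**Theorem 4.** Assume (H1)–(H4).

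(i) $\mathbb EN=\mathbb EN^G+o(T)$. If $\mathbb E|\xi|^3<\infty$, the error is $o(\sqrt T)$.

(ii) In case (A) or (B),
$$\operatorname{Var}N=\operatorname{Var}N^G+\kappa\sum_k\lambda_k^2+o(T)=O(T).$$
If moreover $\liminf\operatorname{Var}N/T>0$, then $N$ satisfies the CLT.

(iii) If $\mathbb E\xi^4=\infty$ and $\sum\lambda_k^2\ge cT$, then $\operatorname{Var}N/T\to\infty$.

We first record some consequences of the hypotheses. By (H1) and the submean inequality, $|u|\le C$ within distance $7/2$ of $J$. Cauchy's estimates give $|u^{(d)}|\le C_d$ and $|u_k^{(d)}|\le C_dT^{-1/2}$ on $J$. They also give the first of the following two inequalities, and the second is its dual:
$$\int_J\Big|\sum_k a_kv_k\Big|^2\le C|a|^2,\qquad \sum_k\Big|\int_J h\cdot v_k\Big|^2\le C\int_J|h|^2. \tag{1}$$
In particular, $m_k:=\int_J|v_k|^2$ satisfies $m_k\le C$ and $\sum m_k\le CT$.

Divide $J$ into intervals with lengths in $[1/2,1]$, called *cells*. Put $r(t,s)=|\sum_kv_k(t)\otimes v_k(s)|$. Apply (H1) to the real and imaginary parts of $u(z)$ and use Cauchy's estimates. For each cell $I$ this gives
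$$\sum_{I'}\sup_{I\times I'}r^2\le C. \tag{2}$$

Call two cells $I,I'$ *far* if $r\le c_1/2$ on $I\times I'$, and *near* otherwise. By (2), each cell is near only $O(1)$ cells. If $t,s$ lie in far cells, the Gram matrix of $u(t),u'(t),u(s),u'(s)$ is at least $(c_1/2)\mathrm{Id}$.

## 3. Characteristic functions

Sections 3 and 4 use only (H1)–(H4) and finite variance. Put
$$\phi(x)=\mathbb Ee^{ix\xi},\qquad\Phi(a)=\prod_k\phi(a_k),\qquad \psi(a)=\sum_k\big(1-|\phi(a_k)|^2\big).$$
If $\xi'$ is an independent copy of $\xi$, then $1-|\phi(x)|^2=\frac12\mathbb E|e^{ix(\xi-\xi')}-1|^2$. Hence $\sqrt\psi$ is even and subadditive. There is also $x_0>0$ such that
$$\psi(a)\ge|a|^2/2\quad\text{whenever }\max_k|a_k|\le x_0. \tag{3}$$

Fix the function $\mathsf K(x)=2\big(\sin(x/2)/(x/2)\big)^2$. It satisfies $\mathsf K\ge\mathbf 1_{[-2,2]}$, and its Fourier transform is bounded and supported in $[-1,1]$.

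**Lemma 5.** (a) For $a,e,e'\in\mathbb R^m$,
$$|\Phi(a)|\le e^{-\psi(a)/2},\qquad \big|\mathbb E\big[\langle e,\boldsymbol\xi\rangle\langle e',\boldsymbol\xi\rangle \exp(i\langle a,\boldsymbol\xi\rangle)\big]\big|\le C|e||e'|\exp(-\psi(a)/4).$$

(b) Let $y^1,\dots,y^d\in\mathbb R^m$ have entries $O(T^{-1/2})$ and Gram matrix at least $c\,\mathrm{Id}$. For every cube $Q\subset\mathbb R^d$ of side $\sqrt T$,
$$\int_Q\exp\Big(-\tfrac14\psi\big(\textstyle\sum_i\theta_iy^i\big)\Big)d\theta\le C.$$
Moreover, $\mathbb P(\max_i|\langle y^i,\boldsymbol\xi\rangle|\le\varepsilon)\le C(\varepsilon+T^{-1/2})^d$.

*Proof.* (a) Put $q_k=1-|\phi(a_k)|^2$. Then $|\phi(a_k)|\le e^{-q_k/2}$, which gives the first bound. Since $\mathbb E\xi=0$, Cauchy–Schwarz gives $|\mathbb E\xi e^{ia_k\xi}|\le\sqrt{q_k}$. Expanding the two linear forms and separating the diagonal terms bounds the expectation by $C|e||e'|(1+\psi)\exp(-\psi/2)$.

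(b) We use the doubling idea of Halász [H]. Write $y(\theta)=\sum\theta_iy^i$. Split $Q$ into $O(1)$ cubes on which every entry of $y(\theta)$ varies by at most $x_0$. If $\theta_0$ minimizes $\psi(y(\theta))$ on such a cube, then on that cube
$$4\psi(y(\theta))\ge\psi(y(\theta-\theta_0))\ge c|\theta-\theta_0|^2 .$$
This proves the integral bound. For the last claim we may assume $\varepsilon\ge T^{-1/2}$. Majorize the indicator by $\prod_i\mathsf K(\langle y^i,\boldsymbol\xi\rangle/\varepsilon)$ and apply Fourier inversion. ∎

For $\theta=(\alpha,\beta)$ put $a(t,\theta)=\alpha u(t)+\beta u'(t)$. Fix
$$A_0=T^{0.49},\qquad A_1=T^{0.52},\qquad B=T^{1/3},\qquad \Theta_i=[-A_i,A_i]\times[-B,B].$$

**Lemma 6 (resonances are rare).** For far cells $I,I'$,
$$\int_{I\times I'}\int_{\Theta_1^2}\exp\Big(-\tfrac14\psi\big(a(t,\theta)+a(s,\theta')\big)\Big)\,d\theta\,d\theta'\,dt\,ds\le C.$$
The region $|\alpha|\ge A_0/2$ contributes $O(T^{-1/20})$.

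*Proof.* By Lemma 5(b), the region $|\alpha|,|\alpha'|\le A_0/2$ contributes $O(1)$. By symmetry, it remains to prove the second claim.

Fix $s\in I'$ and put $L=A_1/\sqrt T=T^{0.02}$. Call $(t,\theta,\theta')\in I\times\Theta_1^2$ *resonant* if $|\alpha|\ge A_0/2$ and $\psi(a(t,\theta)+a(s,\theta'))\le B$. Nonresonant triples contribute at most $T^Ce^{-B/4}$.

Split $I$ into intervals of length at most $\delta/L$. Split the ranges of $\alpha$ and $\alpha'$ into intervals of length at most $\delta\sqrt T$. Here $\delta$ is a small constant. This gives $O(L^3)$ classes of triples.

Take two resonant triples in one class, indexed by $1,2$. Let $y$ be the difference of their vectors $a(t,\theta)+a(s,\theta')$. Then
$$|y_k|\le CT^{-1/2}\big(\delta\sqrt T+\delta A_1/L+B\big)\le x_0 .$$
By (3) and subadditivity, $|y|^2\le2\psi(y)\le8B$. With $h=t_2-t_1$, Taylor's formula gives
$$y=(\alpha_2-\alpha_1)u(t_1)+\alpha_2h\,u'(t_1)+(\alpha_2'-\alpha_1')u(s)+O(|\alpha_2|h^2+B),$$
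where the error is in Euclidean norm. The Gram bound for far cells now implies $|\alpha_2h|\le C(|\alpha_2|h^2+B)$. Since $h=o(1)$, we get $|h|\le CB/A_0$.

The points $t$ that occur in resonant triples therefore form a set of measure $O(L^3B/A_0)$. For each $t$, the integral over $\Theta_1^2$ is $O(L^2)$ by Lemma 5(b). Finally, $L^5B/A_0\le T^{-1/20}$. ∎

## 4. Smoothing the zero count

Let $M_I$ be the number of zeros of $f'$ in the cell $I$, and let $M=\max_IM_I$. By Rolle's theorem, $f$ has at most $M_I+1$ zeros in $I$.

**Lemma 7.** We have $\mathbb EM_I^4\le C$, and $\mathbb P(M>\log^2T)=O(T^{-d})$ for every $d$.

*Proof.* Let $t_0$ be the midpoint of $I$, and let $Z=\sup_{|z-t_0|\le3}|f'(z)|$. The submean inequality gives $\mathbb EZ^2\le C$. Divide $f'$ by the linear factors corresponding to its zeros in $I$, and apply the maximum principle. This gives $|f'|\le(3/5)^{M_I}Z$ on $|z-t_0|\le1$. By Cauchy's estimates, (H3) and Lemma 5(b),
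$$\begin{aligned}\mathbb P(M_I\ge x)&\le\mathbb P\big(Z>(5/4)^x\big)+\mathbb P\Big(\max_{1\le i\le d}|f^{(i)}(t_0)|\le C_d(3/4)^x\Big)\\&\le C_d(e^{-cx}+T^{-d/2}).\end{aligned}$$
Both claims follow, because $M_I\le T^C$ and $d$ is arbitrary. ∎

Put $\gamma=(f,f')$ and $Q_\varepsilon=[-\varepsilon,\varepsilon]\times[-\sqrt\varepsilon,\sqrt\varepsilon]$, for $0<\varepsilon\le1$. Call a cell $I$ *$\varepsilon$-bad* if $\gamma(I)$ meets $Q_\varepsilon$. Let $N_\varepsilon$ be the number of such cells.

**Lemma 8.** Each cell is $\varepsilon$-bad with probability at most $C(\varepsilon+T^{-1/2})$. For $\varepsilon=T^{-0.51}$ we have $\mathbb EN_\varepsilon^2\le CT^{0.98}$.

*Proof.* On a bad cell, $\gamma$ either stays in $2Q_\varepsilon$ or travels inside it between $Q_\varepsilon$ and $\partial(2Q_\varepsilon)$. Inside $2Q_\varepsilon$, changing $f$ by $\varepsilon$ takes time at least $\sqrt\varepsilon/2$. Changing $f'$ by $\sqrt\varepsilon$ requires $\int|f''|\ge\sqrt\varepsilon$. In every case,
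$$\mathbf 1_{\{I\text{ is }\varepsilon\text{-bad}\}}\le C\varepsilon^{-1/2}\int_I\mathsf K(f/\varepsilon)\,\mathsf K(f'/\sqrt\varepsilon)\,(1+|f''|)\,dt. \tag{4}$$

The Fourier transform of $\mathsf K(x/\varepsilon)\mathsf K(y/\sqrt\varepsilon)$ is $O(\varepsilon^{3/2})$. It is supported where $|\alpha|\le\varepsilon^{-1}$ and $|\beta|\le\varepsilon^{-1/2}$. Bound $1+|f''|$ by $2(1+f''^2)$ and apply Lemma 5. This gives probability $O(\varepsilon)$ for $\varepsilon\ge T^{-1/2}$. Monotonicity handles smaller $\varepsilon$.

For $\varepsilon=T^{-0.51}$, the Fourier support lies in $\Theta_1$. Multiply the inequalities (4) for two far cells and use
$$(1+|f''(t)|)(1+|f''(s)|)\le2+f''(t)^2+f''(s)^2.$$
By Lemmas 5(a) and 6, both cells are bad with probability $O(\varepsilon^2)$. There are $O(T)$ near pairs, so $\mathbb EN_\varepsilon^2\le CT^2\varepsilon^2+C\sqrt T$. ∎

For an interval $I$ and a point $p=(x,y)\notin\gamma(I)$, define
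$$W_I(p)=\frac1\pi\int_I\frac{(f'-y)f'-(f-x)f''}{|\gamma-p|^2}\,dt .$$
This is $-1/\pi$ times the change of $\arg(\gamma-p)$ along $I$. We extend it additively to $J$. Between zeros of $f-x$, the vector $\gamma-p$ stays in a half-plane. Hence $|W_I(p)|\le M_I+2$ for a cell $I$ and almost every $p$.

Fix a smooth even function $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Put $w_{A,A'}(\theta)=\chi(\alpha/A)\chi(\beta/A')$. For such a weight $w$, let $\rho$ be its inverse Fourier transform. It is a rescaling of a fixed Schwartz function, with $\int\rho=1$ and $\int|\rho|\le C$. Define
$$S_I[w]=\int W_I(p)\rho(p)\,dp.$$
The kernel $p/|p|^2$ has the distributional Fourier representation $\frac1{2\pi}\int\theta|\theta|^{-2}\sin(\theta\cdot p)\,d\theta$. Therefore
$$S_I[w]=\frac1{2\pi^2}\int_I\int_{\mathbb R^2}\frac{w(\theta)}{|\theta|}\,Y(t,\theta)\,d\theta\,dt, \tag{5}$$
where
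$$Y(t,\theta)=\langle e,\boldsymbol\xi\rangle\sin\langle a,\boldsymbol\xi\rangle=-\partial_e\cos\langle a,\boldsymbol\xi\rangle,\qquad a=a(t,\theta),\quad e=\frac{\beta u'(t)-\alpha u''(t)}{|\theta|}.$$
Here $\partial_e$ is the derivative with respect to $a$ in the direction $e$. The factor $1/|\theta|$ in (5) is locally integrable. Put
$$S_*=S_J[w_{A_0,B}],\qquad S_R=S_J[w_{R,R}].$$

**Proposition 9.** (a) If all parameters of two weights $w,\tilde w$ are at least $R\ge1$, then for every cell $I$,
$$\|S_I[w]-S_I[\tilde w]\|_{L^2}\le C(R^{-1/2}+T^{-1/2})^{1/4}.$$

(b) $\|N-S_*\|_{L^2}=o(\sqrt T)$.

*Proof.* (a) Take $\varepsilon=R^{-1/2}$. If $I$ is not $\varepsilon$-bad, then $|\gamma|\ge\varepsilon$ on $I$, and so
$$|W_I(p)-W_I(0)|\le C(M_I+1)|p|/\varepsilon .$$
For $|p|\le\varepsilon/2$ this follows by comparing the two arguments. For larger $p$ it follows from $|W_I|\le M_I+2$. Since $\int|p||\rho|\le C/R$, we obtain
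$$|S_I[w]-S_I[\tilde w]|\le C(M_I+1)\big(R^{-1/2}+\mathbf 1_{\{I\text{ is }\varepsilon\text{-bad}\}}\big).$$
Now use Hölder's inequality and Lemmas 7 and 8.

(b) Take $\varepsilon=T^{-0.51}$ and $p\in Q_\varepsilon$. Let $I$ be a maximal run of cells that are not bad. On $I$ the zeros of $f$ are simple, and $\gamma$ crosses the vertical axis only clockwise. So their number is $W_I(0)+O(1)$. Also $\gamma$ avoids the segment $[0,p]$, so $|W_I(p)-W_I(0)|\le2$. Each bad cell contributes $O(1+M)$ to both $N$ and $W_J(p)$. Hence
$$|N-W_J(p)|\le C(1+M)(1+N_\varepsilon)\quad\text{for almost every }p\in Q_\varepsilon.$$
For other $p$, the difference is at most $T^C$ by (H4).

For the weight $w_{A_1,B}$, the mass of $|\rho|$ outside $Q_\varepsilon$ is smaller than any power of $1/T$. This is because $A_1\varepsilon$ and $B\sqrt\varepsilon$ are positive powers of $T$. Lemmas 7 and 8 now give
$$\|N-S_J[w_{A_1,B}]\|_{L^2}\le CT^{0.49}\log^2T.$$

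Finally, expand $\mathbb E(S_J[w_{A_1,B}]-S_*)^2$ over pairs of cells. Near pairs contribute $o(T)$ by (a). The difference of the two weights is supported in $\Theta_1\cap\{|\alpha|\ge A_0/2\}$. By (5) and Lemmas 5(a) and 6, far pairs contribute $O(T^2A_0^{-2}T^{-1/20})=O(T^{0.97})$. ∎

## 5. Proof of Theorem 4

### Covariance estimates

Let $(a,e)$ be the vectors attached to $(t,\theta)$, and $(b,e')$ those attached to $(s,\theta')$. For a function $F(a,b)$ write
$$\|F\|_*=\max\big(|F|,|\partial_eF|,|\partial_{e'}F|,|\partial_e\partial_{e'}F|\big),$$
where $\partial_{e'}$ acts on $b$. Then $\|F_1F_2\|_*\le4\|F_1\|_*\|F_2\|_*$.

We have $|a_k|\le|\theta||v_k(t)|$ and $|e_k|\le|v_k(t)|$. For $\theta\in\Theta_0$, all the $a_k$ are uniformly $o(1)$. Taylor expansion of $\log\phi$ and its derivative gives, uniformly on $\Theta_0$,
$$\|\Phi(a)-e^{-|a|^2/2}\|_*=o(1)\,e^{-c|\theta|^2}. \tag{6}$$
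If $\mathbb E|\xi|^3<\infty$, we can expand one order further. The cubic term is purely imaginary, so
$$\|\operatorname{Im}\Phi(a)\|_*\le CT^{-1/2}e^{-c|\theta|^2},\qquad\|\operatorname{Re}\Phi(a)-e^{-|a|^2/2}\|_*=o(T^{-1/2})\,e^{-c|\theta|^2}. \tag{7}$$
Since $\mathbb EY=-\partial_e\operatorname{Re}\Phi(a)$, **part (i)** follows from (5)–(7) and Proposition 9(b).

Put $\tau(t,s)=|\sum_kv_k(t)\otimes v_k(t)\otimes v_k(s)|$, which is $O(T^{-1/2})$. Define
$$\Gamma(t,s)=\begin{cases}r(t,s)^2+\tau(t,s)+\tau(s,t)+1/T&\text{in case (A)},\\ \sum_k|v_k(t)||v_k(s)|&\text{in case (B)}.\end{cases}$$
By (1), $\int_J\tau(t,s)^2ds\le C\sum_k|v_k(t)|^4\le C/T$. Thus $\int_J\tau(t,s)\,ds\le C$. Together with (2), this shows that in both cases
$$r^2\le C\Gamma,\qquad\Gamma\le C,\qquad \iint_{J^2}\Gamma\le CT. \tag{8}$$

We will couple $\xi$ with another centred variable $\zeta$ of variance one, with $\mathbb E\zeta^4<\infty$ in case (A). Let $(\xi_k,\zeta_k)$ be independent copies of $(\xi,\zeta)$, and put $\varrho=\mathbb E\xi\zeta$. Put $\kappa(\xi,\zeta)=\mathbb E\xi^2\zeta^2-1-2\varrho^2$ in case (A), and $\kappa(\xi,\zeta)=0$ in case (B). Superscripts indicate which coefficients are used.

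**Lemma 10.** Assume (A) or (B).

(a) For $t,s$ in far cells and $\theta,\theta'\in\Theta_0$,
$$|\operatorname{Cov}(Y^\xi(t,\theta),Y^\xi(s,\theta'))|\le C\,\Gamma(t,s)\,e^{-c(|\theta|^2+|\theta'|^2)}.$$

(b) Uniformly for $t,s\in J$ and bounded $\theta,\theta'$, the covariance of $Y^\xi(t,\theta)$ and $Y^\zeta(s,\theta')$ equals
$$\partial_e\partial_{e'}\Big\{e^{-(|a|^2+|b|^2)/2}\Big[\cosh(\varrho\langle a,b\rangle)-1+\frac{\kappa(\xi,\zeta)}4\sum_ka_k^2b_k^2\Big]\Big\}+o(\Gamma(t,s)).$$

*Proof.* Let $\ell(x,y)=\log\mathbb Ee^{i(x\xi+y\zeta)}$ near the origin, and put
$$\Lambda(a,b)=\sum_k\big(\ell(a_k,b_k)-\ell(a_k,0)-\ell(0,b_k)\big)=\sum_k\int_0^{a_k}\!\!\int_0^{b_k}\partial_x\partial_y\ell\,dy\,dx .$$
The covariance is obtained by applying $\partial_e\partial_{e'}$ to
$$\frac14\sum_{\sigma,\sigma'=\pm1}\Phi^\xi(\sigma a)\,\Phi^\zeta(\sigma'b)\,\big(e^{\Lambda(\sigma a,\sigma'b)}-1\big). \tag{9}$$

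Write $\Lambda=-\varrho\langle a,b\rangle+\Lambda_1$ and $P=1+|\theta|+|\theta'|$. Note that $\|\langle a,b\rangle\|_*\le P^2r$.

In case (B), continuity of $\partial_x\partial_y\ell$ gives $\|\Lambda_1\|_*=o(P^2\Gamma)$. In case (A), $\partial_x\partial_y\ell$ is of class $C^2$. With $\kappa_{pq}$ denoting the joint cumulants, we obtain
$$\Lambda_1=\sum_{\substack{p,q\ge1\\3\le p+q\le4}}\frac{i^{p+q}\kappa_{pq}}{p!\,q!}\sum_ka_k^pb_k^q+o(P^4/T), \tag{10}$$
with the error measured in $\|\cdot\|_*$. In particular $\|\Lambda_1\|_*\le CP^4(\tau(t,s)+\tau(s,t)+1/T)$. In both cases,
$$\|\Lambda_1\|_*+\|\Lambda\|_*^2\le CP^8\Gamma,\qquad r\|\Lambda_1\|_*+\|\Lambda_1\|_*^2=o(P^8\Gamma). \tag{11}$$
For the second estimate in case (A), use $rx\le\sqrt x\,(r^2+x)$ with $x=\tau(t,s)+\tau(s,t)+1/T=o(1)$.

(a) Take $\zeta=\xi$. Direct differentiation gives
$$\|e^\Lambda-1-\Lambda\|_*\le C\max(1,|e^\Lambda|)\,\|\Lambda\|_*^2,\qquad \|\Phi(a)\|_*\le CP|\Phi(a)|.$$
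For far cells, (3) shows that both $|\Phi(a)\Phi(b)|$ and $|\Phi(a)\Phi(b)e^\Lambda|=|\Phi(a+b)|$ are at most $e^{-c(|\theta|^2+|\theta'|^2)}$. By (11), we may replace $e^\Lambda-1$ in (9) by $-\sigma\sigma'\langle a,b\rangle$, with an error of the size allowed in (a).

The sum then equals $\operatorname{Im}\Phi(a)\operatorname{Im}\Phi(b)\langle a,b\rangle$. In case (A), bound this using (7) and $1/T\le\Gamma$. In case (B), use (6) and $r\le\Gamma$.

(b) For bounded $\theta,\theta'$, (11) gives
$$e^\Lambda-1=e^{-\varrho\langle a,b\rangle}-1+\Lambda_1+o(\Gamma)$$
in $\|\cdot\|_*$. The contribution of $e^{-\varrho\langle a,b\rangle}-1$ to (9) is
$$\operatorname{Re}\Phi^\xi(a)\operatorname{Re}\Phi^\zeta(b)\big(\cosh(\varrho\langle a,b\rangle)-1\big)+\operatorname{Im}\Phi^\xi(a)\operatorname{Im}\Phi^\zeta(b)\sinh(\varrho\langle a,b\rangle).$$
The second term is $O(r/T)$ in case (A) and $o(r)$ in case (B). Either way it is $o(\Gamma)$.

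In case (B), $\Lambda_1$ is itself negligible. In case (A), each term of (10) with $p$ or $q$ odd acquires a factor $\operatorname{Im}\Phi=o(1)$ in (9). Only the term $p=q=2$ remains, and $\kappa_{22}=\kappa(\xi,\zeta)$. Now apply (6). ∎

### The variance

The weight $w_{A_0,B}-w_{R,R}$ vanishes for $|\theta|\le R/2$. By Lemma 10(a) and (8), far pairs contribute at most $CTe^{-cR^2}$ to $\operatorname{Var}(S_*-S_R)$. Near pairs are controlled by Proposition 9(a). With Proposition 9(b), this gives the central approximation
$$\lim_{R\to\infty}\limsup_{n\to\infty}\ T^{-1}\operatorname{Var}(N-S_R)=0. \tag{12}$$

For a weight $w$, let $\lambda_k[w]=\frac12\mathbb E\big[S_J^G[w](G_k^2-1)\big]$. Since $\mathbb E[(G_k^2-1)\cos\langle a,G\rangle]=-a_k^2e^{-|a|^2/2}$, this number is given by (5) with $Y$ replaced by $\partial_e\big(\frac12a_k^2e^{-|a|^2/2}\big)$. Bessel's inequality gives
$$2\sum_k(\lambda_k-\lambda_k[w])^2\le\operatorname{Var}(N^G-S_J^G[w]),\qquad 2\sum_k\lambda_k^2\le\operatorname{Var}N^G. \tag{13}$$

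Integrating Lemma 10(b), we obtain for fixed $R$
$$\operatorname{Cov}(S_R^\xi,S_R^\zeta)=V_R(\varrho)+\kappa(\xi,\zeta)\sum_k\lambda_k[w_{R,R}]^2+o(T). \tag{14}$$
Here $V_R(\varrho)$ is the integral of the $\cosh-1$ term. Its integrand and the $\varrho$-derivative of that integrand are $O_R(r^2)$. So $|V_R|+|V_R'|\le C_RT$ on $[-1,1]$. Also $|\lambda_k[w_{R,R}]|\le C_Rm_k$, so the sum in (14) is $O_R(T)$.

Take $\zeta=\xi$ in (14). With (12), this gives $\operatorname{Var}N=O(T)$. Subtract the same formula for Gaussian coefficients, and let $R\to\infty$ using (12) and (13). This proves the **variance formula in (ii)**.

### The CLT

Write $\xi=h_0(G)$, with $G$ standard Gaussian. Approximate $h_0$ by smooth compactly supported functions, in $L^4$ of Gaussian measure in case (A) and in $L^2$ in case (B). After centring and normalizing, we get $\zeta=h(G)$ with $h,h',h''$ bounded.

By (14), $\limsup T^{-1}\operatorname{Var}(S_R^\xi-S_R^\zeta)$ is as small as we wish. In view of (12), it suffices to prove the CLT for $S_R^\zeta$, with $R$ and $h$ fixed, when its variance is at least $cT$.

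We use [C, Theorem 2.2]. If $H$ is a $C^2$ function of a standard Gaussian vector and has finite fourth moment, then its total variation distance from the Gaussian law with the same mean and variance is at most
$$2\sqrt5\,\big(\mathbb E|\nabla H|^4\big)^{1/4}\big(\mathbb E\|\nabla^2H\|_{\rm op}^4\big)^{1/4}\big/\operatorname{Var}H. \tag{15}$$

By (5), $S_R^\zeta=S(\boldsymbol\zeta)$, where
$$S(x)=\int_JF(X_t)\,dt,\qquad X_t=\sum_kx_kv_k(t).$$
Here $F$ is a fixed smooth even function on $\mathbb R^3$, with $|\nabla F(y)|+|\nabla^2F(y)|\le C(1+|y|)$. Put $Z=1+\sup_J|X_t|$. Then (1) gives
$$|\nabla S|^2\le C\int_J(1+|X_t|^2)\,dt,\qquad\|\nabla^2S\|_{\rm op}\le CZ,\qquad|\nabla\partial_kS|^2\le CZ^2m_k .$$

Evaluate these at $x=\boldsymbol\zeta$. Since $\zeta$ is bounded, $\mathbb E|\langle u(z),\boldsymbol\zeta\rangle|^8\le C|u(z)|^8$. Hence $\mathbb E|\nabla S|^4\le CT^2$. Cauchy's estimates and a sum over cells give $\mathbb EZ^8\le CT$, so $\mathbb EZ^4\le C\sqrt T$.

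The function $\nabla F$ is odd and has linear growth. Lindeberg's theorem and (H2) therefore show that $\mathbb E\nabla F(X_t)\to0$ uniformly in $t$. By (1), $\sum_k|\mathbb E\partial_kS|^2=o(T)$. Apply the Gaussian Poincaré inequality in $L^4$ to each $\partial_kS(h(G_1),\dots,h(G_m))$. We get
$$\mathbb E\max_k|\partial_kS|^4\le8\Big(\sum_k|\mathbb E\partial_kS|^2\Big)^2+C\,\mathbb EZ^4\sum_km_k^2=o(T^2).$$

For $H=S(h(G_1),\dots,h(G_m))$, the chain rule gives $|\nabla H|\le C|\nabla S|$ and $\|\nabla^2H\|_{\rm op}\le C(Z+\max_k|\partial_kS|)$. So (15) is $O(\sqrt T)\,o(\sqrt T)/T=o(1)$. This completes **part (ii)**.

### Infinite fourth moment

Let $h$ be bounded, with $\mathbb Eh(\xi)=\mathbb E\xi h(\xi)=0$ and $\mathbb Eh(\xi)^2=1$. Put $\eta=\mathbb E\xi^2h(\xi)$.

Near $0$, the function $\phi_h(x)=\mathbb E[h(\xi)e^{ix\xi}]/\phi(x)$ is $C^2$, with $\phi_h(0)=\phi_h'(0)=0$ and $\phi_h''(0)=-\eta$. Moreover,
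$$\operatorname{Cov}(Y,h(\xi_k))=-\partial_e\operatorname{Re}\big[\Phi(a)\phi_h(a_k)\big].$$
By (5) and (6), uniformly in $k$,
$$\operatorname{Cov}(S_*,h(\xi_k))=\eta\,\lambda_k[w_{A_0,B}]+o(m_k).$$
Apply Bessel's inequality to the orthonormal family $h(\xi_k)$. With (13) and Proposition 9(b), it gives $\liminf\operatorname{Var}N/T\ge c\eta^2$, where $c$ does not depend on $h$.

If $\eta$ were bounded over all such $h$, the functional $h\mapsto\mathbb E\xi^2h(\xi)$ would be $L^2$-bounded on all bounded functions. This is because the two linear constraints on $h$ are $L^2$-continuous. That would force $\mathbb E\xi^4<\infty$. This proves **part (iii)**. ∎

## 6. The Gaussian variance and trigonometric polynomials

Let $g(t)$ be $\sin t/t$ or $e^{-t^2/2}$. Consider two further conditions.

- **(L1)** For each $L$, $\langle u(z),u(z')\rangle-g(z-z')\to0$ uniformly for $z,z'$ within distance $3$ of $J$ with $|z-z'|\le L$.
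- **(L2)** $\lim_{L\to\infty}\limsup_nT^{-1}\iint_{J^2\cap\{|t-s|>L\}}r^2=0$.

Condition (L1) implies (H3), because $g$ is the Fourier transform of a positive measure with infinite support.

**Proposition 11.** Assume (H1), (H2), (H4), (L1) and (L2). Then $\mathbb EN^G\sim|J|\sqrt{-g''(0)}/\pi$, and $\operatorname{Var}N^G/|J|$ converges to a number $v(g)$ that depends only on $g$. If $g(t)=\sin t/t$, then also
$$\lambda_k=\frac1{2\pi\sqrt3}\int_J(3u_k'^2-u_k^2)\,dt+o(m_k), \tag{16}$$
$$\operatorname{Var}N^G-2\sum_k\lambda_k^2\ge cT\quad\text{for large }n. \tag{17}$$

*Proof.* Put $U=u/|u|$ and $F=\langle U,G\rangle$. The Kac–Rice density of zeros is
$$\frac{\sqrt{\det\operatorname{Cov}(F,F')}}{\pi\operatorname{Var}F}=\frac{|U'|}\pi.$$
With (L1), this gives the mean.

The number $\lambda_k$ is the derivative of $\mathbb EN^G$ with respect to the variance of $G_k$. Differentiating the density gives
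$$\lambda_k=\frac1{2\pi}\int_J\Big(\frac{U_k'^2}{|U'|}-|U'|\,U_k^2\Big)dt .$$
Now (16) follows from (L1).

The quantity $V_R(1)$ in (14) is the integral over $J^2$ of a fixed continuous function of the Gram matrix of $u,u',u''$ at $t$ and $s$. This function is $O_R(r^2)$. By (L1) and (L2), $V_R(1)/|J|$ has a limit depending only on $g$ and $R$. By (12), $\operatorname{Var}N^G/|J|$ therefore converges to a limit depending only on $g$.

For (17), let $H=\int_JH_4(F(s))\,ds$, where $H_4(x)=x^4-6x^2+3$. This variable is orthogonal to every $G_k^2-1$, and $\operatorname{Var}H\le C\iint r^4\le CT$.

Let $x$ and $y$ be the correlations of $F(s)$ with $F(t)$ and $F'(t)$, respectively. The Kac–Rice formula and the addition formula for Hermite polynomials give
$$\operatorname{Cov}(N^G,H)=\frac1\pi\iint_{J^2}|U'(t)|\,(3x^4-6x^2y^2-y^4)\,dt\,ds.$$
By (L1) and (L2),
$$\frac{\operatorname{Cov}(N^G,H)}{|J|}\to\frac1{\pi\sqrt3}\int_{\mathbb R}(3g^4-18g^2g'^2-9g'^4).$$
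Plancherel's theorem gives $\int g^4=2\pi/3$, $\int g^2g'^2=\pi/15$ and $\int g'^2=\pi/3$. Also $|g'|\le1/2$. So the last integral is at least $2\pi-6\pi/5-3\pi/4=\pi/20$.

Bessel's inequality now gives $\operatorname{Var}N^G-2\sum\lambda_k^2\ge\operatorname{Cov}(N^G,H)^2/\operatorname{Var}H\ge cT$. ∎

Since $\mathbb E\xi^4-3\ge-2$, inequality (17) supplies the variance lower bound required in Theorem 4(ii).

**Proof of Theorem 1.** Take $T=n$, and let $J$ be the given interval dilated by $n$. Let the coordinates of $u(t)$ be $n^{-1/2}\cos(kt/n)$ and $n^{-1/2}\sin(kt/n)$ for $1\le k\le n$.

Parseval's identity on horizontal lines gives (H1), while (H2) and (H4) are immediate. Riemann sums give (L1) with $g(t)=\sin t/t$. Summation by parts gives $r(t,s)\le C/(1+\operatorname{dist}(t-s,2\pi n\mathbb Z))$, which implies (L2).

The case $\nu=1$ and [GW] identify $v(g)=c_G/(2\pi)$. By (16), both coordinates of frequency $k$ have
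$$\lambda=\frac{\nu}{2\sqrt3}\Big(\frac{3k^2}{n^2}-1\Big)+o(1)\qquad(k\to\infty).$$
Since $\int_0^1(3y^2-1)^2dy=4/5$, the sum of the squares of these $2n$ numbers is asymptotic to $2\nu^2n/15$. Finally, $\mathbb EN^G=2\nu\sqrt{(n+1)(2n+1)/6}$. Theorem 4 and (17) give all the claims. ∎

## 7. Orthogonal polynomials

### Proof of Theorem 2(a)

Let $\omega$ be the equilibrium density of $\operatorname{supp}\mu$. It is positive and real analytic on $(a',b')$. Put $K_n(x,y)=\sum_{k\le n}p_k(x)p_k(y)$. We use the following limits from [LP, Lemma 3.3]:
$$\frac{K_n(x,x)}n\to\frac{\omega(x)}{\mu'(x)},\qquad\frac{K_n\big(x+\frac z{\pi n\omega(x)},\,x+\frac{z'}{\pi n\omega(x)}\big)}{K_n(x,x)}\to\frac{\sin(z-z')}{z-z'}.$$
They hold locally uniformly for $x\in(a',b')$ and $z,z'\in\mathbb C$.

Take $T=n$, $t=\pi n\int_a^x\omega$, and $u_k(t)=p_k(x)/\sqrt{K_n(x,x)}$. The limits show that $u$ is holomorphic on $J^+$ and satisfies (L1).

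After an affine change, assume $[a',b']=[-1,1]$, and write $x=(z+1/z)/2$. The maximum principle for the polynomial $z^kp_k(x)$ bounds the $p_k$, $k\le n$, within distance $O(1/n)$ of $[a,b]$. This gives (H2). The Christoffel–Darboux formula and Cauchy's estimates then give $r(t,s)\le C/(1+|t-s|)$, and hence (L2).

For $P=\sum y_kp_k$ we have $\int_{-1}^1P^2dx\le C|y|^2$. So the polynomial $z^n(1-z^2)P(x)$ has mean square $O(|y|^2)$ on the unit circle, and hence on every smaller circle. Integrating over $1-C/n\le|z|\le1$ gives (H1).

Finally, critical points of $P/\sqrt{K_n(x,x)}$ are zeros of a polynomial of degree at most $3n$. This gives (H4). Apply Theorem 4(ii) and (17). ∎

### Passing from the bulk to the whole line

The next lemma uses lacunary anti-concentration, as in [TV].

**Lemma 12.** Let $q_0,\dots,q_n$ be holomorphic on a disc, with $|q_k|\le e^M$ there and $M\ge\log^4n$. Let $z_0$ be a point of the disc. Suppose that along some run of consecutive indices, taken in either direction, $\log|q_k(z_0)|$ passes from at least $-C\log n$ to at most $-\log^4n$, in steps of size $O(\log n)$.

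Then, for fixed $R$ and $d$, with probability $1-O(n^{-d})$ the function $\sum\xi_kq_k$ has $O_R(M)$ zeros within hyperbolic distance $R$ of $z_0$.

*Proof.* By Markov's inequality, the function is bounded by $e^{2M}$ except with probability at most $(n+1)e^{-M}$.

Choose $\lceil\log^2n\rceil$ indices whose values $|q_k(z_0)|$ are at least $e^{-M}$ and differ pairwise by factors of at least $n$. Sample each corresponding $\xi_k$ by using a fair coin to choose between two independent copies of $\xi$. For some fixed $\delta>0$, the absolute difference of these copies lies in $[\delta,1/\delta]$ with probability at least $\delta$.

Suppose this happens for exactly $l$ of the indices, and condition on everything except their coins. For large $n$, the $2^l$ possible values at $z_0$ are separated by $\delta e^{-M}/2$. So at most one of them has modulus below $e^{-2M}$. The probability of such a small value is at most $\mathbb E2^{-l}\le(1-\delta/2)^{\log^2n}$.

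Move $z_0$ to the centre by a disc automorphism and apply Jensen's formula. ∎

We will use the following **gluing argument** twice. Split $\mathbb R$ into three parts:

- a bulk with parameter $T$, depending on a small $\delta>0$;
- blocks with geometrically increasing parameters $T_l\in[n^c,\delta^cT]$, which satisfy the hypotheses of Theorem 4(ii) with uniform constants;
- an edge whose zero count has $L^2$ norm $o(\sqrt T)$.

The mean and variance of the count in block $l$ are at most $CT_l$, uniformly. Otherwise some sequence of blocks would contradict Theorem 4 and the Kac–Rice bound $\mathbb EN^G=O(T)$. Endpoints of blocks are immaterial, by Lemma 7.

Summing over blocks, the count outside the bulk has mean at most $(C\delta^c+o(1))T$. Its standard deviation is at most $(C\delta^{c/2}+o(1))\sqrt T$. Let $n\to\infty$ and then $\delta\to0$. The bulk asymptotics for the mean and variance pass to the total count. So does the CLT, provided the limiting variance is positive.

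### Proof of Theorem 2(b)

Let $A(\vartheta)^2=(1-\cos\vartheta)^\alpha(1+\cos\vartheta)^\beta\sin\vartheta$ and $\varphi_k(\vartheta)=A(\vartheta)p_k(\cos\vartheta)$. By [Sz, Theorems 7.32.2 and 8.21.13], there are $\eta\in[0,1/2)$ and an affine function $\gamma_0$ such that
$$|\varphi_k(\vartheta)|\le C+C\big((k+1)\sin\vartheta\big)^{-\eta}, \tag{18}$$
$$\varphi_k(\vartheta)=\sqrt{2/\pi}\,\cos(k\vartheta+\gamma_0(\vartheta))+O\Big(\frac1{k\sin\vartheta}\Big)\quad\text{if }k\sin\vartheta\ge1. \tag{19}$$

**Bulk and blocks.** Put $u_k(t)=\sqrt{\pi/n}\,\varphi_k(t/n)$. The bulk consists of the angles in $[\delta,\pi-\delta]$, with $T=n$. The blocks are the dyadic intervals $[\vartheta,2\vartheta]$ between $\vartheta_0\asymp n^{-3/4}$ and $\delta$, and their reflections in $\pi/2$. Such a block has parameter $n\vartheta$. We check the hypotheses on each piece, writing $T$ for its parameter.

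For $z=e^{i\vartheta}$ and $0\le\operatorname{Im}\vartheta\le1$, we have $|A(\vartheta)|\asymp|E(z)|$, where $E(z)=(1-z)^{\alpha+1/2}(1+z)^{\beta+1/2}$. For $P=\sum y_kp_k$, the function $z^nE(z)P((z+1/z)/2)$ has Hardy $H^2$ norm $O(|y|)$. Integrating over circles gives (H1).

By (18), the functions $z^k(1-z^2)^{1/2}E(z)p_k((z+1/z)/2)$ are uniformly bounded on the unit circle, and hence in the disc. This gives (H2). Both arguments work on neighbourhoods of $J$ of any fixed width. Condition (H4) holds because $A'/A$ is rational in $z$.

Summing (18) and (19) gives $\langle u(t),u(s)\rangle-\sin(t-s)/(t-s)\to0$ for real $t,s$ at bounded distance. The error terms contribute $O(\log T/T)$. Vitali's theorem gives (L1). In the bulk, (L2) follows as in part (a).

In the bulk, Vitali's theorem also lets us differentiate (19) in $t$, with error $o(1)$ as $k\to\infty$. Put $L=\pi-2\delta$. Then (16) gives
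$$\lambda_k=\frac{L}{2\pi\sqrt3}\Big(\frac{3k^2}{n^2}-1\Big)+o(1).$$
So the bulk count satisfies the CLT, and its variance divided by $n$ tends to
$$\frac{c_GL}{2\pi}+\frac{L^2}{15\pi^2}(\mathbb E\xi^4-3).$$
At $L=\pi$ this is half of the positive constant in Theorem 1 with $\nu=1$.

**Edge.** It remains to treat $|x|\ge\cos\vartheta_0$. The polynomials $q_k(z)=z^np_k((z+1/z)/2)$ have degree at most $2n$ and are bounded by $n^C$ on the unit circle. So they are bounded by $\exp(Cn^{1/4})$ on the disc $|z|<1+\vartheta_0$.

The edge corresponds to real $z\in[-1,1]$ and to arcs of length $O(\vartheta_0)$ at $\pm1$. This set is covered by $O(\log n)$ hyperbolic discs of bounded radius, with real centres $z_0$ satisfying $1/2\le|z_0|\le1-\vartheta_0$.

Up to a normalizing factor $n^{O(1)}$, the polynomial $p_k(x)$ equals [Sz, (4.3.2)]
$$\sum_j\binom{k+\alpha}{k-j}\binom{k+\beta}{j}\Big(\frac{x-1}2\Big)^j\Big(\frac{x+1}2\Big)^{k-j}.$$
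For $x=\cosh y>1$ all terms are positive. The $j$th term is within a factor $n^{O(1)}$ of the square of the $j$th term in the expansion of $(\sinh\frac y2+\cosh\frac y2)^k$. The case $x<-1$ is symmetric. Hence
$$\log|q_k(z_0)|=(n-k)\log|z_0|+O(\log n).$$

Lemma 12 therefore bounds the edge count by $O(n^{1/4}\log n)$, with probability $1-O(n^{-d})$ for every $d$. The count never exceeds $n$, so its $L^2$ norm is $o(\sqrt n)$. The gluing argument completes the proof. ∎

## 8. Proof of Theorem 3

Put $s_j=\log(c_j/c_{j+1})$, so that $s_j-s_{j-1}=D_j>0$. To an index range $[j_1,j_2]$ attach the points $x=\pm e^s$ with $s_{j_1}\le s\le s_{j_2}$.

We describe the decomposition at the end $j=0$. The other end is treated in the same way after reversing the polynomial, which exchanges $p$ and $q$.

- If $p=1$, the bulk starts at an index close to $\delta n$. Below it are dyadic blocks $[j,2j]$, with parameter $\sqrt j$, down to $j_0\asymp n^{1/5}$.
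- If $p=0$, the bulk starts at $j_0\asymp n^{3/5}$, and there are no blocks.

The bulk has parameter $\sqrt n$.

### Bulk and blocks

On each piece, with $T$ its parameter, we have $d_j\asymp T^2$, $j_2-j_1\asymp T^2$ and $\min(j_1,n-j_2)/T\to\infty$. Put
$$K(s)=\sum_kc_k^2e^{2ks},\qquad U_k(s)=\frac{c_ke^{ks}}{\sqrt{K(s)}},\qquad\pi_k=U_k(s)^2 .$$
Choose $j=j(s)$ with $s_{j-1}\le s\le s_j$, and let $\sigma=(2D_j)^{-1/2}\asymp T$.

The sequence $\log\pi_k$ is concave, has its maximum at $j$, and has second differences $-2D_k$. By (R), $D_k\asymp T^{-2}$ for $|k-j|\le cT^2$, and $D_k/D_j\to1$ for $|k-j|=O(T)$. Consequently, for each fixed $R$,
$$\pi_k\le C_RT^{-1}e^{-R|k-j|/T}\quad\text{for all }k,$$
$$\pi_k\sim\frac{e^{-(k-j)^2/(2\sigma^2)}}{\sigma\sqrt{2\pi}}\quad\text{for }|k-j|\le RT.$$
Thus $\sum_k\pi_ke^{2z(k-j)/\sigma}\to e^{2z^2}$, locally uniformly in $z\in\mathbb C$ and uniformly in $s$. It follows that $U$ extends holomorphically, with
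$$U_k(s+z/\sigma)=\sqrt{\pi_k}\,e^{z(k-j)/\sigma-z^2+o(1)},\qquad\langle U(s+z/\sigma),U(s+z'/\sigma)\rangle\to e^{-(z-z')^2/2}. \tag{20}$$

Let $t(s)=\int\langle U',U'\rangle^{1/2}ds$ be arc length. By (20), $t(s+z/\sigma)-t(s)\to z$ locally uniformly. Hence $u(t)=U(s(t))$ is holomorphic on the required neighbourhood. It satisfies (L1) with $g(t)=e^{-t^2/2}$, and
$$|u_k(z)|\le CT^{-1/2}e^{-|k-j(t)|/T}\qquad(|z-t|<4). \tag{21}$$
For the negative axis, use a second, distant copy of the $t$-interval, with coordinates $(-1)^ku_k$.

Each value of $j$ occupies a $t$-interval of length $\sim\sqrt{D_j/2}\asymp1/T$. Therefore
$$|J|\sim\sqrt2\sum_{j_1<j\le j_2}\sqrt{D_j}.$$

Estimate (21) contains (H2). It also gives $\sum_k|u_k|\le C\sqrt T$ and $\int_{J^+}|u_k|\,dA\le C/\sqrt T$. So (H1) follows from
$$|\langle y,u\rangle|^2\le\Big(\sum_k|u_k|\Big)\Big(\sum_k y_k^2|u_k|\Big).$$
Condition (H4) holds as in Theorem 2(a).

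For arc-length coordinates $t,t'$ on either copy, (21) yields
$$\sum_k|v_k(t)||v_k(t')|\le Ce^{-c|t-t'|}.$$
This is condition (B). It also gives (L2), except for pairs on different copies with $|t-t'|$ bounded. For those pairs the kernel is $\sum_k(-1)^kU_k(s+z/\sigma)U_k(s+z'/\sigma)$. Consecutive terms cancel asymptotically by (20), and (21) controls the tails. So this kernel and its derivatives tend to $0$, and (L2) holds.

By Theorem 4 and Proposition 11, the bulk count has mean $\sim|J|/\pi$ and variance $(v(g)+o(1))|J|$.

### Edge

Let $x_1=e^{s_{j_0}}$. We bound the number of zeros in $[-x_1,x_1]$.

If $p=1$, take $q_k(x)=c_kx^k/(c_{j_0}x_1^{j_0})$ on the disc $|x|<2x_1$. For a large constant $C$ we have $s_{Cj_0}-s_{j_0}\ge\log2$. So the largest $|q_k(2x_1)|$ occurs at some $k\le Cj_0$, and it is at most $2^{Cj_0}$. For $j_0\le k\le2j_0$, the numbers $\log q_k(x_1)$ decrease in bounded steps from $0$ to below $-cj_0$. Lemma 12 gives $O(n^{1/5})$ zeros.

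If $p=0$, let $x_*=e^{s_0}$, so that $\log(x_1/x_*)\asymp n^{-2/5}$. Take $q_k(x)=c_kx^k/c_0$ on the disc $|x|<x_1(1+n^{-2/5})$. There,
$$\log|q_k|\le Ckn^{-2/5}-ck(k-1)/n\le Cn^{1/5}.$$
Cover $[-x_1,x_1]$ by $O(\log n)$ hyperbolic discs of bounded radius, with real centres satisfying $x_*/2\le|z_0|\le x_*$. For $0\le k\le n/2$, the numbers $\log|q_k(z_0)|$ decrease in bounded steps from $0$ to below $-cn$. Lemma 12 gives $O(n^{1/5}\log n)$ zeros.

In both cases the edge count has $L^2$ norm $o(n^{1/4})$. The gluing argument gives the stated mean, together with
$$\operatorname{Var}N_n=(\pi v(g)+o(1))\,\mathbb EN_n.$$
The Gaussian elliptic ensemble satisfies (R), as shown below. Applying this formula to it identifies $\pi v(g)=c_E>0$. The CLT now follows from Theorem 4(ii) and gluing.

### Verification of (R)

For Weyl polynomials, $D_j=\frac12\log(1+1/j)$, and we take $(p,q)=(1,0)$. For elliptic polynomials, $D_j=\frac12\log(1+1/j)+\frac12\log(1+1/(n-j))$, and we take $(p,q)=(1,1)$. In both cases $\omega=1/2$.

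For a radial weight, put $\mathcal V(s)=V(e^s)$. Then $\mathcal V''=e^{2s}\Delta V(e^s)>0$, $\mathcal V'(-\infty)=0$ and $\mathcal V'(\infty)\ge1+\epsilon$. Also $\mathcal V'/\mathcal V''\to1/2$ as $s\to-\infty$.

For $0\le y\le n$, let $\sigma_y^2$ be the variance of the probability density proportional to $\exp\big(2(y+1)s-2n\mathcal V(s)\big)$. We have
$$c_j^{-2}=2\pi\int\exp\big(2(j+1)s-2n\mathcal V(s)\big)\,ds,$$
and differentiating its logarithm twice in $j$ gives
$$D_j=2\int_{-1}^1(1-|h|)\,\sigma_{j+h}^2\,dh .$$

The density is log-concave. Its mode $s^*$ solves $\mathcal V'(s^*)=(y+1)/n$ and is bounded above. On $[s^*-1,s^*+1]$ we have $n\mathcal V''\asymp y+1$, so $\sigma_y^2\asymp1/(y+1)$.

The function $\log\mathcal V''$ is uniformly continuous on every half-line $(-\infty,C]$. Laplace's method therefore gives $\sigma_y^2\sim1/(2n\mathcal V''(s^*))$, uniformly as $y\to\infty$. Thus (R) holds with $(p,q)=(1,0)$ and
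$$\omega=(\mathcal V'/\mathcal V'')\circ(\mathcal V')^{-1},\qquad\omega(0)=1/2.\qquad∎$$
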